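\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathrm{E}\,}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\GG}{\mathcal{G}}
\begin{document}

\title{A continuous N\'eel transition at every coupling in the half filled
Hubbard model with infinite and with finite coordination number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the half filled Hubbard model in a staggered field, in infinite
dimensions and on Bethe lattices of large but finite coordination number $z$.
In infinite dimensions we prove for all $U>0$ that the ordered solution is
unique, that the N\'eel transition is never of first order, and that the cubic
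Landau coefficient is positive at every critical point. A Ward inequality shows
that the ordered phase exists for all $U>0$, without any Fermi liquid assumption
or expansion in $U$. We then remove the limit of infinite coordination. For
every $U>0$ and every sufficiently large finite $z$, the model has a spontaneous
staggered magnetization at positive temperature, and this magnetization sets in
continuously.
\end{abstract}
\maketitle

\section{Introduction}

In the limit of infinite coordination number the Hubbard model reduces to an
Anderson impurity in a self-consistent bath \cite{MV,GKKR}. Kopietz \cite{K}
wrote down these equations in a staggered field and derived a Ward identity from
them. He concluded that for small $U$ the staggered susceptibility diverges at a
temperature $T_N>0$. His argument assumes that the symmetric phase is a Fermi
liquid and that the impurity model can be expanded in $U$. To infer order he also
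assumes that no other instability comes first. Perturbation theory indicates
that Hartree-Fock theory gives the correct exponent of $T_N$, but not the correct
prefactor \cite{vD}. Numerical solutions show a continuous transition at larger
$U$ as well \cite{num}. The rigorous work on these equations that we know of uses
an approximate impurity solver and concerns the paramagnetic phase \cite{CKP}.

For finite coordination number, Mishra and Senthilkumar \cite{MS} have recently
proved N\'eel order on $\mathbb Z^d$ for sufficiently large $U/t$. Their proof
covers the ground state for $d\ge3$ and low temperatures for $d\ge4$. Lieb's
theorem gives ground state order for all $U>0$ if the two sublattices differ in
size \cite{Lieb}. We know of no published proof for equal sublattices at
intermediate coupling, and of none that determines the order of the transition.
Here we settle both questions for locally tree-like lattices of large finite
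degree.

The hamiltonian is
\begin{equation}
{\cal H}=-\frac{t}{\sqrt z}\sum_{\langle ij\rangle\sigma}
(c^\dagger_{i\sigma}c_{j\sigma}+{\rm h.c.})
+U\sum_i(n_{i\uparrow}-\tfrac12)(n_{i\downarrow}-\tfrac12)
-h\sum_i\varepsilon_i(n_{i\uparrow}-n_{i\downarrow}),
\label{H}
\end{equation}
where $\varepsilon_i=\pm1$ labels the two sublattices and $T=1/\beta$ is the
temperature. We consider it in two settings.

The first is that of Ref.~\cite{K}, namely the self-consistency equations for
$z=\infty$. The density of states $\rho$ may be any even, bounded, continuous
probability density with $\rho(0)>0$ and variance $t^2$. This includes the
Gaussian of the hypercubic lattice and the semicircle of the Bethe lattice. We
write $m(h)$ for the staggered magnetization and $M=m(0^+)$.

In the second setting $z$ is finite and fixed. We take any sequence of finite
$z$-regular bipartite graphs whose shortest loop becomes infinitely long. These
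graphs have equal sublattices and no boundary. We shall show that for $h>0$ the
thermal average of $\varepsilon_i(n_{i\uparrow}-n_{i\downarrow})$ has a
thermodynamic limit $m_z(h)$, which is also its value on the infinite Bethe
lattice. We put $M_z=m_z(0^+)$.

Our results are the following.

{\bf (A)} {\it Let $z=\infty$ and $U,T>0$. For $h>0$ there is exactly one
solution aligned with the field. It has a limit for $h\to0^+$, which is
continuous in $(U,T)$. Exactly one of three cases occurs:
\begin{itemize}
\item[(i)] $M>0$, and there is exactly one aligned ordered solution at $h=0$;
\item[(ii)] $M=0$ and $m\sim\chi h$ with $0<\chi<\infty$;
\item[(iii)] $M=0$ and $m\sim{\rm const}\cdot h^{1/3}$.
\end{itemize}
Near every point of type (iii) the equation of state is a convergent series
\begin{equation}
h=c_1(U,T)\,m+c_3(U,T)\,m^3+\dots,\qquad c_3>0 .
\label{landau}
\end{equation}}

{\bf (B)} {\it There is a constant $C$, depending only on the shape of $\rho$,
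such that $M>0$ for all $U>0$ and all $T<t\exp[-C(U/t+t/U)]$.}

{\bf (C)} {\it For every compact set of positive $(U,T)$ there is a $z_0$ with
the following property. For all $z\ge z_0$, $M_z$ is continuous on this set and
$|M_z-M|\le Cz^{-1/2}$, where $M$ belongs to the semicircle. At each point $m_z$
is of type (i), (ii) or (iii), and Eq.~(\ref{landau}) holds near the points of
type (iii). In particular, for every $U>0$ and $z\ge z_0(U)$ the model (\ref{H})
has a N\'eel phase at positive temperature, which is entered continuously.}

Several of our tools are borrowed. The Lee-Yang theorem for fermions in a static
field is due to Rayudu {\it et al.}\ \cite{RMZT}; we need a version with a
frequency dependent bath, and prove it below. The use of holomorphic self-maps
and of cubic normal forms follows work on the Dyson equation of random matrix
theory \cite{HRS,AEK}. The spectral flow estimate in Sec.~IV adapts an idea of
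Vafa and Witten \cite{VW}.

\section{Self-consistency equations and their analytic structure}

In Secs.~II--IV we set $t=1$. The letters $c,C$ denote positive constants that
may change from line to line.

Put $c_{i1}=c_{i\downarrow}$ and $c_{i2}=\varepsilon_ic^\dagger_{i\uparrow}$.
The two species then have the same hopping and feel the same potential
$h\varepsilon_i$. Their interaction is $-U(n_1-\frac12)(n_2-\frac12)$, so the
model is invariant under $SU(2)$ rotations of the species \cite{YZ}. The impurity
action on the sublattice $\varepsilon=1$ is
\begin{equation}
S_{imp}=\int_0^\beta d\tau\Big[\sum_{\alpha=1,2}
\bar\psi_\alpha(\partial_\tau+h+\Delta)\psi_\alpha
-U(n_1-\tfrac12)(n_2-\tfrac12)\Big].
\end{equation}
Here $\Delta$ multiplies $e^{i\omega\tau}$ by $\Delta(\omega)$, and $\omega$ runs
over the fermionic Matsubara frequencies.

We define the impurity model by expanding in $\Delta$ around the isolated atom.
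Atomic correlation functions are bounded uniformly in their order, so the $n$-th
term is at most $C(C\|\Delta\|_2)^n/n!$. The partition function $\ZZ$ and the
unnormalized correlation functions are therefore entire in $h$, $U$ and
$\Delta\in\ell^2$. After rescaling $\tau$ they are also analytic in $T$. We write
\begin{equation}
G(\omega)=\langle\psi_1\bar\psi_1\rangle(\omega)=\frac1{\zeta(\omega)+\Sigma(\omega)},
\quad\zeta=i\omega+h+\Delta,\quad m=T\sum_\omega[G(\omega)+G(-\omega)].
\end{equation}
The equation of motion, applied to both legs, gives
$\zeta-\zeta^2G=Um/2-U^2G_c(\omega)$. Here $G_c$ is the Fourier coefficient of the
bounded correlation function of $(n_2-\frac12)\psi_1$. Hence
$\Sigma(\pm\infty)=Um/2$. Let $\cal C$ be the space of sequences with a common
limit at $\pm\infty$, with the supremum norm. Then $\Sigma$ is a holomorphic
function with values in $\cal C$ wherever $\ZZ$ and all $G(\omega)$ are nonzero.

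To close the equations put $W=h+\Sigma$, $\xi=i\omega+W$ and
$y=\xi(\omega)\xi(-\omega)$. Perfect nesting gives the lattice relations \cite{K,GKKR}
\begin{equation}
G(\omega)=\xi(-\omega)I(y),\quad\Delta(\omega)=\xi(\omega)s(y),\quad
I(y)=\int\frac{\rho(\epsilon)d\epsilon}{y+\epsilon^2},\quad s(y)=\frac1{yI(y)}-1 .
\label{lattice}
\end{equation}
The self-consistency condition is the fixed point equation
\begin{equation}
W=\Psi_h(W)\equiv h+\Sigma[h,\Delta(W)] .
\label{loop}
\end{equation}
It is covariant under the spin flip $h\to-h$, $W(\omega)\to-W(-\omega)$. We call
$W$ {\it aligned} if it lies in the open convex set
$\WW=\{W\in{\cal C}:\inf_\omega\re W>0\}$. We call it {\it real} if
$W(-\omega)=\overline{W(\omega)}$, and {\it paramagnetic} if in addition $\re W=0$.

We need three properties of Eq.~(\ref{lattice}).
\begin{itemize}
\item On $\WW$ we have $\re\Delta>0$. Indeed $G=\int\rho f$ with
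$1/f=\xi(\omega)+\epsilon^2/\xi(-\omega)$, and $\re f>\re\xi(\omega)|f|^2$ for
$\epsilon\ne0$.
\item For $y>0$ the functions $I$ and $s$ decrease, while $yI$ and $ys=1/I-y$
increase to $1$. So $-yI'/I$ and $-ys'/s$ lie in $(0,1)$. The ratio $\lambda=s/I$
tends to $[\pi\rho(0)]^{-2}$ at $y=0$ and to $1$ at $y=\infty$, so $c\le\lambda\le C$.
\item The derivatives of $\Delta(\omega)$ with respect to $W(\pm\omega)$ are
$O(\omega^{-2})$. Hence the derivative $D\Psi_h$ is a compact operator on $\cal C$.
\end{itemize}

We call $W$ {\it causal} if $W=W_\infty-\int d\sigma(E)/(i\omega+E)$, with
$W_\infty$ real, $|W_\infty-h|\le U/2$, and a positive measure $\sigma$ of mass at
most $U^2/4$. We use the standard consequences of the Lehmann representation
\cite{Lutt,GKKR,CKP}. For causal $W$ one has $\Delta=-\int d\mu(E)/(i\omega+E)$
with a probability measure $\mu$. The impurity model is then an Anderson
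hamiltonian, $\ZZ$ and $G(\omega)$ are nonzero, and $\Psi_h(W)$ is again causal.
The causal set is convex, and it is compact under pointwise convergence. Since
$|\Delta|\le1/|\omega|$ on this set, pointwise convergence of $W$ implies norm
convergence of $\Psi_h(W)$.

{\it Random phase representation.} Let $\phi(\tau)$ be white noise with covariance
$U\delta(\tau-\tau')$. Put $\theta(\tau)=\int_0^\tau\phi$ and $\phi_0=T\theta(\beta)$.
Up to a constant, the interaction is the average of $\exp[-i\int\phi(n_1-n_2)]$;
compare Ref.~\cite{FG}. At a real point write $\zeta=b+ia$, with $b$ even and $a$
odd in $\omega$, and suppose $b\ge0$. Species 1 has the propagator
\begin{equation}
R=(b+iH)^{-1},\qquad H=a+\phi .
\end{equation}
The operator $H$ is self-adjoint, being $e^{-i\theta}(-i\partial_\tau)e^{i\theta}$
plus a bounded term. The propagator of species 2 has the complex conjugate kernel.
The weight of $\phi$ is the Gaussian measure times $|D|^2$, with
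\[
D=2\cosh[\beta(h+i\phi_0)/2]\,\det[1+(\partial_\tau+i\phi+h)^{-1}\Delta].
\]
Both $D$ and the kernel of $DR$ are bounded uniformly in $\phi$, by the expansion
in $\Delta$. Let $\E$ denote the normalized average. Then $G(\omega)=\E R(\omega,\omega)$.
Define
\begin{equation}
K(\omega,\omega')=\E|R(\omega,\omega')|^2,\qquad V=K-{\rm diag}\,|G|^2 .
\end{equation}
$K$ is the transverse spin correlation function of the impurity, and
$V(\omega,\omega')$ is the variance of $R(\omega,\omega')$. All entries of $V$ are
positive. Indeed, $R$ is continuous in $\theta$ near a generic constant field, and
there $R(\omega,\omega')$ changes to first order in $\phi(\omega-\omega')$. From
$R+R^\dagger=2RbR^\dagger$ we obtain
\begin{equation}
\re G=Kb,\qquad\re\Sigma=|G|^{-2}\,Vb .
\label{reG}
\end{equation}
At a real point with $b\ge0$ and $b\not\equiv0$ we thus have $\ZZ>0$, $\re G>0$
and $\re\Sigma>0$.

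{\it Lee-Yang property.} These inequalities extend to complex parameters. Take any
connected holomorphic family with $\re h\ge0$ and $\re\zeta\ge0$ that contains a
real point with $b\not\equiv0$. We claim that on the whole family
\begin{equation}
\ZZ\neq0,\qquad\re G(\omega)>0,\qquad\re\Sigma(\omega)>0 .
\label{LY}
\end{equation}

First suppose $\inf\re\zeta>0$, and allow the two species to have different baths.
Consider one free species with factors $e^{x_j\sigma}$, $\sigma=1-2n$, inserted at
the times $\tau_j=j\beta/N$. Its partition function $P(x)$ is a Fredholm
determinant. It vanishes only if there is a nonzero antiperiodic $f$ with
$(\partial_\tau+h+\Delta)f=0$ between the insertions and
$f(\tau_j^+)=e^{-2x_j}f(\tau_j^-)$. For $\re x_j\ge0$ this is impossible, because
it would give
\[
0=\re\langle f,(h+\Delta)f\rangle
+\tfrac12\sum_j\big(|f(\tau_j^-)|^2-|f(\tau_j^+)|^2\big)>0 .
\]
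Concentrating the interaction at the times $\tau_j$ amounts to applying
$\exp[(\beta U/4N)\sum_j\partial_{x_j}\partial_{x_j'}]$ to $P(x)P(x')$. These are
ferromagnetic Ising bonds. By the Asano--Lieb--Sokal theorem \cite{LS}, such bonds
preserve the absence of zeros in the region $\re x_j,\re x_j'>0$. We move a small
part of $h$ into the $x_j$ and $x'_j$ and let $N\to\infty$. Hurwitz's theorem then
gives $\ZZ\ne0$.

Adding $\alpha$ to $\Delta(\omega)$, for one species and one frequency, multiplies
$\ZZ$ by $1+\alpha G(\omega)$. This factor cannot vanish for
$\re\alpha>-\re\zeta(\omega)$. Hence $\re G\ge\re\zeta\,|G|^2$, which means
$\re\Sigma\ge0$. For a general family we replace $h$ by $h+0^+$ and use Hurwitz's
theorem again. The inequalities are strict at the real point, and so they are
strict everywhere by the open mapping theorem. This proves Eq.~(\ref{LY}). In
particular, $\Psi_h$ is a holomorphic map of $\WW$ into itself, both for $\re h>0$
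and for $h=0$.

The same proof applies to Eq.~(\ref{H}) on a finite graph of degree at most $z$.
One multiplies the equation for $f$ at site $i$ by $\varepsilon_i$ and uses
$\sigma=\varepsilon_i(1-2n_i)$. The hopping term is then antihermitian for real $t$,
and its norm is at most $\sqrt z|t|$. Hence the Green function at a site with
$\varepsilon_i=1$ is holomorphic for $\re h>\sqrt z\,|\im t|$, and there
\begin{equation}
\re G\ge(\re h-\sqrt z\,|\im t|)\,|G|^2 .
\label{LYlattice}
\end{equation}

\section{Staggered susceptibility and order of the transition}

{\it Uniqueness in a field.} Let $W\in\WW$ be a fixed point. Measure perturbations
by $\|\delta W\|_W=\sup|\delta W|/\re W$. For $|k|\le1$ the map
\begin{equation}
\varrho\mapsto i\,\im W+\re W\,\frac{1+k\varrho}{1-k\varrho}
\label{disc}
\end{equation}
sends the unit disc into the right half plane. Apply the Schwarz lemma to
$\Sigma(\omega)$ along these discs, with $k=\delta W/\re W$ at each frequency. This
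gives $\|D\Psi_h\|_W\le\sup\re\Sigma/(\re h+\re\Sigma)$. The bound equals $1$ for
$h=0$ and is smaller than $1$ for $\re h>0$.

Suppose that $1$ is not an eigenvalue of $D\Psi_h$. By compactness, $W$ is then an
attracting fixed point of $\frac12({\rm id}+\Psi_h)$, which also maps $\WW$ into
itself. Let $W'\in\WW$ be another fixed point. Start the iteration at
$W+\varrho(W'-W)$, with $\varrho$ in a thin complex neighborhood of $[0,1]$. Each
component of each iterate is holomorphic in $\varrho$ and has positive real part.
The iterates converge to $W$ for small $\varrho$. By Vitali's theorem they do so at
$\varrho=1$ as well, and hence $W'=W$.

For $\re h>0$ there is thus at most one solution in $\WW$, real or not. For $h>0$
a solution $W_h$ exists, by Schauder's theorem on the causal set with $\re W\ge h$.

{\it Uniqueness of the ordered solution.} Now let $h=0$, and let $W\in\WW$ be a real
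fixed point. We show that $1$ is not an eigenvalue. Otherwise there is a real
eigenvector with $\|\delta W\|_W=1$. Let $\delta\Delta$ and $\delta G$ be the
corresponding variations; the impurity and the lattice give the same $\delta G$.

By Eq.~(\ref{lattice}), both $\re G$ and $\re\Delta$ have the form
$f(|\xi|^2)\re\xi$ with $\eta=-yf'/f\in(0,1)$. The gradient of this expression in
the $\xi$-plane has length
\[
f\,\big[1-4\eta(1-\eta)(\re\xi)^2/|\xi|^2\big]^{1/2}<f .
\]
Therefore, at every frequency,
\begin{equation}
|\re\delta G|<\re G,\qquad|\re\delta\Delta|<\re\Delta .
\label{strict}
\end{equation}
Summing the first inequality gives $|\delta m|<m$, that is,
$|\delta W(\infty)|<W(\infty)$. So $|\delta W|/\re W$ attains its maximum at some
finite $\omega_0$, and it is bounded away from $1$ outside a finite set.

Put $k_\omega=\delta\Delta/\re\Delta$. The Schwarz lemma for the lattice step gives
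$|k_\omega|\le|\delta W(\omega)|/\re W(\omega)$. Thus $|k_\omega|=1$ only on a finite
set $S$, and $|k_\omega|\le\vartheta<1$ elsewhere. We move $\Delta(\omega)$ along
discs of the form (\ref{disc}). On $S$ we use $k_\omega$ and a parameter $\varrho$.
Off $S$ we use $k_\omega/\vartheta$ and a second parameter $\varrho'$. Let
$f(\varrho,\varrho')$ be the resulting $\Sigma(\omega_0)$. It has positive real part
by Eq.~(\ref{LY}), so at the origin
\[
|\partial_\varrho f|+|\partial_{\varrho'}f|\le2\re f,\qquad
|\partial_\varrho f+\vartheta\,\partial_{\varrho'}f|=2|\delta W(\omega_0)|=2\re f .
\]
These relations force $|\partial_\varrho f|=2\re f$. Hence $f(\cdot,0)$ is a
M\"obius map of the disc onto the right half plane, and $f(\varrho,0)$ must
approach the imaginary axis or infinity as $\varrho\to1$.

However, $k_\omega\ne1$ by Eq.~(\ref{strict}). So $(\varrho,\varrho')=(1,0)$ is a
finite real point, with $b=0$ on $S$ and $b>0$ elsewhere. By Eq.~(\ref{reG}),
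$f(1,0)$ is finite and has positive real part. This is a contradiction.

A real ordered solution, if there is one, is therefore the only zero-field solution
in $\WW$. By the implicit function theorem it continues analytically in $(h,U,T)$,
and it is the limit of $W_h$. This is case (i).

{\it The paramagnetic kernel.} Let $W_0$ be a causal paramagnetic solution. There
$\re\Sigma=0$, while $\re\Sigma\ge0$ for every perturbation with
$\re\delta\Delta\ge0$ and $\re\delta h\ge0$. It follows that
$J(\omega,\omega')=\partial\Sigma(\omega)/\partial\Delta(\omega')$ is real and
nonnegative, and that $e=\partial_h\Psi_h\ge1$. By Eq.~(\ref{reG}),
$J(\omega,\omega')+J(\omega,-\omega')>0$, also for $\omega=\infty$. The lattice step
reads
\[
\delta\Delta(\omega)=s(1-\eta)\,\delta W(\omega)+s\eta\,\delta W(-\omega),
\qquad\eta=-ys'/s\in(0,1).
\]
Thus $D\Psi_0$ is compact and all its entries are positive. By the Krein-Rutman
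theorem \cite{KR}, its spectral radius $r$ is a simple eigenvalue. The eigenvector
$v$ satisfies $\inf v>0$, and the left eigenvector $\ell$ is strictly positive.
Both are even in $\omega$. We normalize $\ell(v)=1$.

Every limit point $W_0$ of $W_h$ as $h\to0^+$ is a causal solution with
$\re W_0\ge0$. By Eq.~(\ref{reG}) it is either in $\WW$ or paramagnetic. In the
second case $r\le1$. To see this, expand $\Psi_h(W_h)$ around the paramagnetic
point $i\,\im W_h$:
\[
\re W_h=he+D\Psi_0\,\re W_h+o(\|\re W_h\|),\qquad h\le\|\re W_h\| .
\]
Divide by $\|\re W_h\|$ and use compactness. A subsequence converges to a vector
$q\ge0$ of norm one with $q\ge D\Psi_0q$. Applying $\ell$ gives $r\le1$.

Conversely, let $W_0$ be any causal paramagnetic solution with $r\le1$. If $r<1$,
the implicit function theorem gives a solution
$W_0+h(1-D\Psi_0)^{-1}e+O(h^2)$. It lies in $\WW$ for small $h>0$, so it equals
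$W_h$. This is case (ii).

{\it The critical point.} It remains to treat $r=1$. The linear map
$(\delta W,\delta h)\mapsto((1-D\Psi_0)\delta W-e\,\delta h,\ \ell(\delta W))$ is
invertible, because $\ell(e)>0$. For $(U,T)$ near the given point, the complex
solutions near $(W_0,0)$ therefore form one analytic curve, parametrized by
$x=\ell(W)$. By spin flip symmetry $h$ and $m$ are odd in $x$:
\begin{equation}
h=\tilde c_1x+\tilde c_3x^3+\dots,\qquad m=\gamma x+O(x^3).
\label{curve}
\end{equation}
At the given point $\tilde c_1=0$, $\gamma=2v(\infty)/U>0$ and
$W=W_0+xv+O(x^2)$. Hence every small $x$ with $|\arg x|$ bounded away from $\pi/2$
from below gives a solution in $\WW$.

Uniqueness now determines the leading term of $h(x)$. If $h(x)$ vanished
identically, the values $x>0$ would give a continuum of real ordered solutions,
which we have excluded. So $h=\tilde c_nx^n+\dots$, with $n\ge3$ odd and
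$\tilde c_n$ real and nonzero. Take a small $h>0$.
\begin{itemize}
\item If $\tilde c_n<0$, there are roots with $\arg x\approx\pm\pi/n$.
\item If $\tilde c_n>0$ and $n\ge5$, there are roots with $\arg x\approx\pm2\pi/n$.
\end{itemize}
Either possibility gives two solutions in $\WW$ for the same field. Therefore
$n=3$ and $\tilde c_3>0$. This is case (iii), and eliminating $x$ gives
Eq.~(\ref{landau}).

At nearby $(U,T)$ the solution $W_h$ is the positive root of Eq.~(\ref{curve}).
Differentiate Eq.~(\ref{loop}) along the curve at $x=0$ and apply the left
eigenvector. This shows that $c_1$ is a positive multiple of $1-r$, where $r$ now
belongs to the continued paramagnetic solution. Consequently
\begin{equation}
\chi\asymp(1-r)^{-1}\quad(r<1),\qquad M\asymp(r-1)^{1/2}\quad(r>1).
\end{equation}
In all three cases the local description shows that $W_h$ has a limit for
$h\to0^+$ and that this limit is continuous in $(U,T)$. This completes the proof
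of (A). At high temperature case (ii) holds, because after rescaling by $\beta$ the
problem is a small perturbation of $t=0$, where $D\Psi_0=0$.

\section{Ward inequality and proof of symmetry breaking for all $U$}

If $M=0$, Sec.~III provides a causal paramagnetic solution with $r\le1$. We show
that its existence implies $L\equiv\ln\beta\le C(U+1/U)$, which is statement (B).
We may assume $\beta\ge4$. In this section constants depend only on $\rho$.

At the paramagnetic point we have $b=0$, $G=-iu$ and $R=-i\Gamma$, with
$\Gamma=H^{-1}$ self-adjoint. The kernel $K$ is symmetric, and
$K(-\omega,-\omega')=K(\omega,\omega')$. By Eq.~(\ref{lattice}),
\begin{equation}
a(\omega)=\omega[1+w(\omega)],\qquad
w(\omega)=\int\frac{d\mu(E)}{\omega^2+E^2}=\frac{\lambda u}{\omega},
\qquad|u|\le\min(C,|\omega|^{-1}).
\end{equation}
Since $w$ decreases, $w(\omega)\le C/\omega$ for all real $\omega\ge\pi T$. We use
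the notation
\[
\langle f,Kg\rangle=\sum_{\omega,\omega'}f(\omega)K(\omega,\omega')g(\omega'),\qquad
\langle f,K^-g\rangle=\sum_{\omega,\omega'>0}f(\omega)K(\omega,-\omega')g(\omega').
\]
The local susceptibility is $\chi_l=T\langle1,K1\rangle=T\,\E\Tr\Gamma^2$. We put
$F=1+1/U+2\chi_l$.

{\it Step 1: stability.} The perturbation $\delta W=v$ gives $\delta\Delta=sv$,
$\delta\Sigma=rv$ and $\delta G=K(sv)$. Since
$\delta G=u^2(\delta\Delta+\delta\Sigma)$ and $u^2(1+s)=I$, the condition $r\le1$
gives $K(sv)\le sv/\lambda$. The Schur test then yields
\begin{equation}
\langle f,Kf\rangle\le\sum_\omega f^2/\lambda\qquad\mbox{for all }f\ge0 .
\label{stab}
\end{equation}

{\it Step 2: the Ward inequality.} For a bosonic frequency $\nu$ we have
$e^{-i\nu\tau}He^{i\nu\tau}=H+d$, with $d(q)=a(q+\nu)-a(q)$. Take $\nu=2\omega>0$,
and average the $(-\omega,-\omega)$ element of the resolvent identity. This gives
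\[
-2u(\omega)=\sum_qd(q)\,\E\big[\Gamma(-\omega,q)\,\Gamma(q+2\omega,\omega)\big].
\]
By the Schwarz inequality,
\begin{equation}
2u(\omega)\le\sum_{p+p'=2\omega}|a(p)+a(p')|\,\big[K(\omega,p)K(\omega,p')\big]^{1/2}.
\label{ward0}
\end{equation}
Introduce the vectors $\alpha_p=\big(1;\,(E,p)/(p^2+E^2)\big)$ in
$\mathbb R\oplus L^2(\mu;\mathbb R^2)$. They satisfy
\begin{equation}
|\alpha_p|^2=1+w(p),\qquad a(p)+a(p')=(p+p')\,\alpha_p\cdot\alpha_{p'} .
\label{alpha}
\end{equation}
If $p'<0$ in Eq.~(\ref{ward0}), then $p>|p'|$. The squared distance of
$\alpha_{p'}$ from the line through $\alpha_p$ is then at least
\[
\int\frac{E^2(p-p')^2\,d\mu}{(p'^2+E^2)^2(p^2+E^2)}
\ge\int\frac{E^2p'^2\,d\mu}{(p'^2+E^2)^3}\equiv\kappa(p').
\]
For such pairs $(\alpha_p\cdot\alpha_{p'})^2\le[1+w(p)][1+w(p')-\kappa(p')]$. For
pairs of positive frequencies the same bound holds without $\kappa$. Bounding
geometric by arithmetic means in Eq.~(\ref{ward0}), we arrive at
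\begin{equation}
\frac{u(\omega)}{\omega}\le\sum_pK(\omega,p)[1+w(p)]-\sum_{p>0}K(\omega,-p)\,\kappa(p).
\label{ward}
\end{equation}
Without its last term this is a form of Anderson's theorem on the Cooper
logarithm \cite{And}. The last term drives the instability. Multiply by
$w(\omega)$ and sum over $\omega$. By Eq.~(\ref{stab}),
$\langle w,Kw\rangle\le\sum wu/\omega$, and we are left with
\begin{equation}
2\langle w,K^-\kappa\rangle\le\langle w,K1\rangle .
\label{gain}
\end{equation}

{\it Step 3: a lower bound on $K^-$.} Let $g(\omega)=\Gamma(\omega,\omega)$, and let
$g_e$ be its even part in $\omega$. Under $\phi\to-\phi$ the even part changes sign
and the odd part does not, so the two are uncorrelated. With
$N_\alpha(\omega)=\psi_\alpha(\omega)\bar\psi_\alpha(\omega)$, Wick's theorem at fixed
$\phi$ gives
\[
\langle N_1(\omega)N_1(\omega')\rangle-\langle N_1(\omega)N_2(\omega')\rangle
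=K(\omega,\omega')-2\,\E g_e(\omega)g_e(\omega').
\]
By the $SU(2)$ symmetry of the species, the left side equals
$\langle\psi_1(\omega)\bar\psi_2(\omega)\psi_2(\omega')\bar\psi_1(\omega')\rangle$.
This is the average of one matrix element of each propagator, so its modulus is at
most $K(\omega,\omega')$. Hence $0\le\E g_e(\omega)g_e(\omega')\le K(\omega,\omega')$.
Since $g_e$ is even, the same bound holds with $K(\omega,-\omega')$.

Let $f\ge0$ be even and summable, and put $g_f=\sum fg=\sum fg_e$. The mode $\phi_0$
shifts $H$ by a constant, so $\E\partial_{\phi_0}g_f=-\langle f,K1\rangle$. Let
$\cal S$ be the logarithmic derivative of the weight $e^{-\phi_0^2/2UT}|D|^2$ with
respect to $\phi_0$. Integration by parts gives
\[
\E g_f{\cal S}=\langle f,K1\rangle,\qquad
\E{\cal S}^2=-\E\partial_{\phi_0}{\cal S}=\beta/U+2\,\E\Tr\Gamma^2\le\beta F .
\]
The zeros of $D$ cause no difficulty, because $D$ and $Dg_f$ are smooth. By the
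Schwarz inequality,
\begin{equation}
\big(T\langle f,K1\rangle\big)^2\le FT\,\E g_f^2
\le FT\min\big(\langle f,Kf\rangle,\,4\langle f,K^-f\rangle\big).
\label{CR}
\end{equation}

{\it Step 4: the local susceptibility.} We claim that
\begin{equation}
\chi_l\le C\big(1+U+\sqrt{UL}\big).
\label{chil}
\end{equation}
Write $\|A\|_*^2=T\,\E\Tr A^\dagger A$, so that $\chi_l=\|\Gamma\|_*^2$. Let $P$
average a function over the translations $\tau\to\tau+\tau'$ with
$0\le\tau'\le\delta\le1$. Its multiplier is at most $\min(1,2/|\omega|\delta)$ in
modulus. So Eq.~(\ref{stab}) gives $\|P\Gamma P^\dagger\|_*^2\le C/\delta$.

Let $\Pi$ be the spectral projection of $H$ on $[-1,1]$. The eigenvalues of $H$ lie
within $C$ of the numbers $\omega+\phi_0$, so $\|\Gamma(1-\Pi)\|_*\le C$. For $\psi$ in
the range of $\Pi$ we have $\|\partial_\tau(e^{i\theta}\psi)\|\le C\|\psi\|$.
Divide the time circle into intervals $B$ with lengths between $\frac12$ and $1$,
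and put
\[
Q_B=\int_Bd\tau\,\frac1\delta\int_0^\delta d\tau'\,[\theta(\tau+\tau')-\theta(\tau)]^2 .
\]
If $Q_B\le\epsilon$ for all $B$, the Sobolev inequality on each interval gives
$\|(1-P)\psi\|^2\le C(\delta^2+\epsilon)\|\psi\|^2$. We fix a small $\epsilon$ and take
$\delta$ small enough that this factor is below $1/16$.

In the Gaussian measure, $Q_B$ is a positive quadratic form with mean at most
$U\delta$ and norm at most $U\delta^2$. For $U\delta\le\epsilon/4$, the event
$Q_B>\epsilon$ therefore has Gaussian probability at most
$p_0=\exp(-\epsilon/8U\delta^2)$. This event depends only on $\phi$ in a window of
length $l\le2$, and we claim that
\begin{equation}
\E\big[1_{Q_B>\epsilon}\,|\Gamma(\tau,\tau')|^2\big]\le e^Up_0 .
\label{holder}
\end{equation}
It suffices to check this for a finite bath. Let ${\cal H}_0$ be the free Anderson
hamiltonian and ${\cal H}_1={\cal H}_0+\frac U2(n_1-n_2)^2$. Average over $\phi$
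outside the window. What remains is a trace with two spin operators of norm one.
The evolution is generated by ${\cal H}_1$ outside the window, and by ${\cal H}_0$
interspersed with unitaries inside it. H\"older's inequality bounds this trace by
\[
(\Tr e^{-\beta{\cal H}_1})^{1-l/\beta}(\Tr e^{-\beta{\cal H}_0})^{l/\beta}
\le e^{U}\,\Tr e^{-\beta{\cal H}_1},
\]
which proves Eq.~(\ref{holder}).

The configurations with some $Q_B>\epsilon$ thus contribute at most
$C\beta^2e^Up_0$ to $\|(1-P)\Gamma\|_*^2$. This is bounded if we choose
$1/\delta=C(1+U+\sqrt{UL})$. Then $\|(1-P)\Gamma\|_*\le\frac14\|\Gamma\|_*+C$.
Together with $\|\Gamma\|_*\le\|P\Gamma P^\dagger\|_*+2\|(1-P)\Gamma\|_*$ this
proves Eq.~(\ref{chil}).

{\it Step 5: a stable solution is metallic.} Let $\nu=2\pi Tn$ with $n\ge1$, and put
$w_\nu(\omega)=w(|\omega|+\nu)$ and $b_\nu=1+w_\nu$. The operator $H+d$ of Step 2 is
unitarily equivalent to $H$. Nevertheless, a net number $n$ of eigenvalues crosses
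zero upwards on the way from $H$ to $H+d$. This is evident for $a=\omega$, where
$d=\nu$. It holds in general by continuity in the bounded operator $a-\omega$.

By Eq.~(\ref{alpha}), $d(q)\le\nu|\alpha_{q+\nu}||\alpha_q|$. Also
$1+w(p)\le k^2[1+w(kp)]$ for $k\ge1$. Hence $d\le C\nu b_\nu$, except at the
frequencies with $|q|<\nu/16$ or $|q+\nu|<\nu/16$. There are at most $n/2$ of
these. A perturbation of rank $n/2$ changes the number of crossings by at most
$n/2$. So at least $n/2$ eigenvalues cross zero along $H+xb_\nu$, $0\le x\le C\nu$.

It follows that $b_\nu^{1/2}\Gamma b_\nu^{1/2}$ has at least $n/2$ eigenvalues of
modulus at least $1/C\nu$, for almost every $\phi$. Taking the Hilbert-Schmidt norm
and using Eq.~(\ref{CR}), we find
\[
c/\nu\le T\langle b_\nu,Kb_\nu\rangle\le2F+2T\langle w_\nu,Kw_\nu\rangle
\le2F+Cw(\nu).
\]
The last step uses Eq.~(\ref{stab}) and $w_\nu\le\min(w(\nu),C/|\omega|)$. Hence, with
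$\omega_1=c/F$,
\begin{equation}
c\le\omega\,w(\omega)\le C\qquad\mbox{for }\pi T\le\omega\le\omega_1 .
\label{metal}
\end{equation}
If $\omega_1\le CT$, then $L\le CF$ and we can pass to Eq.~(\ref{end}) below. So we
assume $\omega_1>CT$.

In the range (\ref{metal}) we also have $\kappa\ge cw$. To see this, fix a small
$\epsilon$ and let $\omega\ge\pi T/\epsilon$. The energies $|E|\le\epsilon\omega$
contribute at most $2\epsilon^2w(\epsilon\omega)\le C\epsilon/\omega$ to $w(\omega)$.
The energies $|E|\ge\omega/\epsilon$ contribute at most
$2w(\omega/\epsilon)\le C\epsilon/\omega$. The remaining energies therefore carry half
of $w(\omega)$, and for them the integrands of $\kappa$ and $w$ are comparable. The
bound extends to $\pi T\le\omega\le\pi T/\epsilon$ because $\kappa(\omega)/\omega^2$
decreases.

{\it Step 6: conclusion.} Let $f$ be the restriction of $w$ to $|\omega|\le\omega_1$,
and put $Y=T\langle f,K1\rangle$. By Eqs.~(\ref{CR}) and (\ref{stab}),
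$T\langle w-f,K1\rangle\le C(F/\omega_1)^{1/2}\le CF$. Equations (\ref{CR}) and
(\ref{gain}) then give
\[
Y^2\le4FT\langle f,K^-f\rangle\le CFT\langle w,K^-\kappa\rangle\le CF(Y+F),
\]
so that $Y\le CF$. On the other hand $K(\omega,\omega)\ge u^2$, and
Eq.~(\ref{metal}) gives $Y\ge T\sum fu^2\ge c\ln(\omega_1/T)$. With
Eq.~(\ref{chil}) we obtain
\begin{equation}
L\le CF\le C\big(1+U^{-1}+U+\sqrt{UL}\big).
\label{end}
\end{equation}
Hence $L\le C(U+1/U)$, and (B) is proved.

\section{Symmetry breaking at finite coordination number}

We now return to Eq.~(\ref{H}) at finite $z$, with $(U,T)$ in a compact set and
$0<h\le1$. Constants may depend on this set, but not on $z$ or $h$.

{\it Thermodynamic limit.} Consider a sequence of graphs whose neighborhoods of a
marked site stabilize. By the linked cluster theorem, the coefficient of $t^n$ in
the local Green function depends only on the ball of radius $n$. So the Taylor
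coefficients at $t=0$ converge. By Eq.~(\ref{LYlattice}) and Vitali's theorem,
$G(\omega)$ converges for all real $t$ and $h>0$, and the limit is analytic in $h$.
The Lehmann representation gives $|G|\le1/|\omega|$ and $|\re G|\le C/\omega^2$.
Hence $G$ converges in $\ell^2$, and the magnetization converges as well. This
defines $m_z(h)$, identifies it with its value on the Bethe lattice, and shows
that $m_z(h)>0$.

{\it Cavity recursion.} We use the cavity construction \cite{LSS} on finite rooted
trees in which each vertex above the leaves has $z-1$ children. Let $\GG$ be the
sequence of all time ordered correlation functions of the fermions at the root,
with the supremum norm over times and orders. For a physical tree $\|\GG\|\le1$.
Let $G$ be its two-point part, and put $\Delta(\omega)=t^2G(-\omega)$.

Attach $k$ spin flipped copies of such a tree to a new root, and expand in the $k$
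new bonds. The term of order $N$ is a sum over partitions of the $N$ hopping events
into $j$ blocks of even size, with one block for each branch that is used. Each
partition carries the factor $k(k-1)\cdots(k-j+1)\,z^{-N/2}$. For $k=z-1$ or $k=z$,
this factor is $1+O(N^2/z)$ for pairings and at most $1/z$ for all other
partitions.

The pairings with factor $1$ reproduce the impurity expansion of Sec.~II with bath
$\Delta$. The remainder is at most $z^{-1}\sum_NC^NN^2B_N/N!$, where $B_N$ is the
number of partitions of $N$ objects. This sum converges for every $C$, because
$\sum_N B_Nx^N/N!=\exp(e^x-1)$. The estimate holds on bounded sets of complex $\GG$
and complex parameters. For physical trees the denominator is at least the atomic
partition function, by the Peierls-Bogoliubov inequality. The recursion therefore
takes the form
\begin{equation}
\GG'=\GG_{imp}[\Delta]+z^{-1}{\cal E}_z(\GG).
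\label{cavity}
\end{equation}
Both $\GG_{imp}$ and ${\cal E}_z$ are bounded and Lipschitz on physical data,
uniformly in $z$. For large $z$ they are also holomorphic and uniformly bounded
near every causal solution of the $z=\infty$ equations, including those at $h=0$.

We already know that $\Delta$ converges as the depth of the tree grows. By
Eq.~(\ref{cavity}), the upper limit of the distance between the sequences $\GG$ of
two deep trees is at most $C/z$ times itself. So for large $z$ the whole sequence
$\GG$ converges, and its limit is a fixed point of Eq.~(\ref{cavity}). We write
$\Delta_{z,h}$ for the corresponding bath.

{\it Reduction to Eq.~(\ref{loop}).} Fix a point $(U_0,T_0)$. Let $W_{0^+}$ be the
limit found in Sec.~III for the semicircle, and $\Delta_{0^+}$ its bath. Near this
solution we can solve Eq.~(\ref{cavity}) for $\GG$ in terms of $\Delta$, by the
contraction principle. With $W=h+\Sigma[h,\Delta]$ and $\xi=i\omega+W$, the remaining
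equations are
\begin{equation}
\Delta(\pm\omega)=\frac{t^2}{\xi(\mp\omega)+\Delta(\mp\omega)}+O(1/z).
\label{bethe}
\end{equation}
The error is holomorphic with values in $\ell^2$. Without it, Eq.~(\ref{bethe}) is
solved by Eq.~(\ref{lattice}) for the semicircle. The Jacobian with respect to
$\Delta(\pm\omega)$ is $1-t^4|G|^4$. It is positive because $t^2|G|^2=s/(1+s)$, and it
tends to $1$ for large $\omega$. We can therefore eliminate $\Delta$ as well, and
obtain
\begin{equation}
W=\Psi_h(W)+O(1/z),\qquad m_z=m[h,\Delta(W)]+O(1/z).
\label{pert}
\end{equation}
The second relation is the recursion with $k=z$. The errors are holomorphic in
$(W,h,U,T)$ on a neighborhood that does not depend on $z$. They respect reality and
spin flip symmetry.

{\it The finite lattice selects this neighborhood.} In each of the cases (i)--(iii),
$\Delta_{0^+}$ is isolated among the zero-field solutions at $(U_0,T_0)$. In case
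(iii) this is because $\tilde c_3\ne0$. Choose $\delta$ so small that the closed ball
of radius $\delta$ around $\Delta_{0^+}$ in $\ell^2$ contains no other such solution.
Choose $h_0$ so that the bath $\Delta_h$ of $W_h$ lies within $\delta/2$ of
$\Delta_{0^+}$ for $h\le h_0$. We claim that $\Delta_{z,h}$ stays in the ball for all
$0<h\le h_0$, provided that $z$ is large and $(U,T)$ is close to $(U_0,T_0)$.

Suppose this fails along a sequence with $z\to\infty$ and $(U,T)\to(U_0,T_0)$. The
baths satisfy $|\Delta_{z,h}|\le t^2/|\omega|$, so they are precompact in $\ell^2$.
Every limit is real, has $\re\Delta\ge0$, and solves Eq.~(\ref{bethe}) without error.
At a positive field these properties imply $\Delta=s\xi$ with $s>0$ and
$s(1+s)|\xi|^2=t^2$, which is Eq.~(\ref{lattice}). By uniqueness the limit is then
$\Delta_h$. In particular, $\Delta_{z,h_0}$ eventually lies inside the ball.

Since $\Delta_{z,h}$ is continuous in $h>0$, there are fields $h_z\le h_0$ at which it
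lies on the boundary of the ball. Pass to a convergent subsequence. If the limiting
field is positive, we contradict the choice of $h_0$. If it is zero, we contradict
the choice of $\delta$. This proves the claim.

{\it Proof of (C).} For all $0<h\le h_0$ the finite lattice thus solves
Eq.~(\ref{pert}) near $W_{0^+}$. The three local problems of Sec.~III are stable
under the $O(1/z)$ perturbation.

In cases (i) and (ii) the operator $1-D\Psi_0$ is invertible. So the local solution
is unique, analytic in $(h,U,T)$, and within $O(1/z)$ of the one for $z=\infty$. In
case (i) this gives $M_z=M+O(1/z)>0$. In case (ii) spin flip symmetry makes $m_z$ odd
in $h$, so $M_z=0$ and the susceptibility is finite.

In case (iii) the solutions again form a curve (\ref{curve}), with coefficients
changed by $O(1/z)$. In particular $\tilde c_3$ and $\gamma$ remain positive. Since
$m_z(h)>0$, the lattice selects the unique small positive root. Thus $M_z=0$ if
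$\tilde c_1\ge0$. Otherwise $M_z^2$ is an analytic function that vanishes with
$\tilde c_1$ and differs from its $z=\infty$ counterpart by $O(1/z)$. So $M_z$ is
continuous, $|M_z-M|\le Cz^{-1/2}$, and Eq.~(\ref{landau}) holds.

Finitely many such neighborhoods cover the compact set. For the last assertion of
(C), fix $U$ and take a temperature interval that reaches from the range of (B) up
to the high temperature range of type (ii). This completes the proof.

\section{Conclusions}

We have shown that the half filled Hubbard model on a Bethe lattice of large finite
degree has a N\'eel phase at positive temperature for every $U>0$, and that the
transition is continuous. The field is removed at fixed $z$, after the
thermodynamic limit, so the statement concerns the lattice hamiltonian itself.

For $z=\infty$ the conclusion of Ref.~\cite{K} now holds at every coupling and
without its assumptions. Metallic behavior of a stable paramagnet is derived in
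Eq.~(\ref{metal}). Competing instabilities are excluded because the linearized map
has a simple leading eigenvalue in the staggered spin channel. The symmetric phase
can end only through a divergence of the staggered susceptibility, and there is no
tricritical point. Since $W_{0^+}$ is continuous, the state selected by a weak
staggered field has no first order Mott transition at any $T>0$.

Several questions remain open. The bound (B) has the expected form $e^{-Ct/U}$ at
weak coupling, but its constant is not sharp, and at strong coupling it lies far
below the expected $T_N\sim t^2/U$. We have not shown that $r$ crosses $1$ only once
as a function of $T$, or that it does so with nonzero slope. Our exponents are
therefore stated in terms of $r-1$ and $h$. The threshold $z_0$ is not explicit.
Finally, for the hypercubic lattice our results concern the $d=\infty$ equations.
The cavity recursion uses the independence of different branches, and it does not
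give order on $\mathbb Z^d$ at finite $d$.

\begin{thebibliography}{99}
\bibitem{MV} W. Metzner and D. Vollhardt, Phys. Rev. Lett. {\bf 62}, 324 (1989).
\bibitem{GKKR} A. Georges, G. Kotliar, W. Krauth, and M. J. Rozenberg,
Rev. Mod. Phys. {\bf 68}, 13 (1996).
\bibitem{K} P. Kopietz, arXiv:cond-mat/9305005.
\bibitem{vD} P. G. J. van Dongen, Phys. Rev. Lett. {\bf 67}, 757 (1991);
T. Schauerte and P. G. J. van Dongen, arXiv:cond-mat/0202492.
\bibitem{num} M. Jarrell, Phys. Rev. Lett. {\bf 69}, 168 (1992);
E. G. C. P. van Loon, arXiv:2401.04042.
\bibitem{CKP} \'E. Canc\`es, A. Kirsch, and S. Perrin-Roussel, arXiv:2406.03384.
\bibitem{MS} A. Mishra and A. Senthilkumar, arXiv:2612.23527.
\bibitem{Lieb} E. H. Lieb, Phys. Rev. Lett. {\bf 62}, 1201 (1989);
S.-Q. Shen, Z.-M. Qiu, and G.-S. Tian, {\it ibid.} {\bf 72}, 1280 (1994).
\bibitem{RMZT} C. Rayudu, T. Misawa, A. Zhao, and J. Takahashi, arXiv:2609.23942.
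\bibitem{HRS} J. W. Helton, R. Rashidi Far, and R. Speicher,
Int. Math. Res. Not. {\bf 2007}, rnm086.
\bibitem{AEK} O. Ajanki, L. Erd\H{o}s, and T. Kr\"uger,
Commun. Pure Appl. Math. {\bf 70}, 1672 (2017).
\bibitem{VW} C. Vafa and E. Witten, Commun. Math. Phys. {\bf 95}, 257 (1984).
\bibitem{YZ} C. N. Yang and S. C. Zhang, Mod. Phys. Lett. B {\bf 4}, 759 (1990).
\bibitem{Lutt} J. M. Luttinger, Phys. Rev. {\bf 121}, 942 (1961).
\bibitem{FG} S. Florens and A. Georges, Phys. Rev. B {\bf 66}, 165111 (2002).
\bibitem{LS} T. Asano, J. Phys. Soc. Jpn. {\bf 29}, 350 (1970);
E. H. Lieb and A. D. Sokal, Commun. Math. Phys. {\bf 80}, 153 (1981).
\bibitem{KR} K. Deimling, {\it Nonlinear Functional Analysis}
(Springer, Berlin, 1985), Sec.~19.
\bibitem{And} P. W. Anderson, J. Phys. Chem. Solids {\bf 11}, 26 (1959).
\bibitem{LSS} C. Laumann, A. Scardicchio, and S. L. Sondhi,
Phys. Rev. B {\bf 78}, 134424 (2008).
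\end{thebibliography}
\end{document}
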